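\documentclass{elsarticle}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{fact}{Fact}
\newtheorem{defn}{Definition}

\begin{document}
\begin{frontmatter}
\title{Twists and the Classification of Metrically Homogeneous Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A twist of a graph is a permutation of its distances which turns the path metric into another path metric. Bannai and Bannai, for finite distance-regular graphs, and Coulson, for metrically homogeneous graphs, found the same four twists. We prove a common generalization which covers all distance-transitive graphs. We then classify the twistable metrically homogeneous graphs of generic type up to isomorphism: there are exactly five in each finite diameter $\delta\ge5$. This follows from a proof of Cherlin's classification conjecture for countable metrically homogeneous graphs.
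\end{abstract}
\end{frontmatter}

\section{Introduction}

A countable connected graph is \emph{metrically homogeneous} if every isometry between finite sets of vertices, in the path metric, extends to an automorphism. The problem of classifying these graphs goes back to Moss \cite{Moss} and Cameron \cite{Cam}. Cherlin gave a catalog and conjectured that it is complete \cite{Che11,Che22}.

A \emph{twist} of a connected graph $\Gamma$ with path metric $d$ is a permutation $\sigma$ of the nonzero distances such that $\sigma\circ d$ is the path metric of a graph $\Gamma^\sigma$. We call $\Gamma$ \emph{twistable} if it has a non-trivial twist. In diameter $\delta$, and for $\epsilon=0,1$, put
\[
\rho(i)=\min(2i,\,2(\delta-i)+1),\qquad
\tau_\epsilon(i)=\begin{cases}\delta+\epsilon-i&\text{if $\min(i,\delta+\epsilon-i)$ is odd,}\\ i&\text{otherwise.}\end{cases}
\]
Bannai and Bannai \cite{BB} showed that $\rho^{\pm1},\tau_0,\tau_1$ are the only non-trivial twists of finite distance-regular graphs other than cycles. Coulson \cite{Cou} obtained the same list for metrically homogeneous graphs of generic type. She also found the numerical parameters of the twistable ones, and left their classification up to isomorphism open.

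Section \ref{sec:twists} removes both finiteness and homogeneity from the first of these results. Section \ref{sec:twistable} settles the isomorphism problem, using the structure theorem of Section \ref{sec:structure}. The main results follow; the terminology is explained in Section \ref{sec:basics}.

\hrulefill

\begin{thm}\label{T1}
Let $\Gamma$ be a triangle-regular graph other than a cycle; for example, a distance-transitive or distance-regular graph of any cardinality. If $\sigma$ is a non-trivial twist of $\Gamma$, then the diameter is finite and $\sigma$ is one of $\rho,\rho^{-1},\tau_0,\tau_1$.
\end{thm}

\begin{thm}\label{T2}
For $3\le\delta<\infty$, the twistable metrically homogeneous graphs of generic type and diameter $\delta$ are the following.
\begin{itemize}
\item Five graphs determined by their triangles, one for each set of parameters in rows (a)--(d) of Table \ref{tab}.
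\item For $\delta=3,4$ only, the graphs $\Gamma[m,m']$ of Section \ref{sec:twistable}, where $3\le m,m'\le\infty$ and $(m,m')\ne(3,3)$.
\end{itemize}
The twisted graph is isomorphic to the original exactly in rows (c) and (d) and for the graphs $\Gamma[m,m]$.
\end{thm}

\begin{thm}\label{T3}
Let $\Gamma$ be metrically homogeneous of generic type, with $3\le\delta\le\infty$. A finite metric space embeds in $\Gamma$ if and only if all its triangles are permissible and it contains no Henson constraint of $\Gamma$.
\end{thm}

\hrulefill

\bigskip

Cherlin classified the graphs of non-generic type \cite{Che11}, and determined which classes of the form described in Theorem \ref{T3} are amalgamation classes \cite{Che22}. Diameter at most $2$ is covered by Lachlan and Woodrow \cite{LW}. Thus Theorem \ref{T3} proves that his catalog is complete.

The case $\delta=3$ of Theorem \ref{T3} is due to Amato, Cherlin and Macpherson \cite{ACM}, and we quote it. Cherlin has a partial treatment of diameter $4$ \cite{Che4}, and reductions for bipartite graphs and for infinite diameter \cite{Che22}. The introduction of \cite{Ara} reports that a proof of the whole conjecture has been announced on Cherlin's web page, but not published. We have not seen that argument, and we claim no priority over the announcement. Theorem \ref{T1} is independent of the conjecture.

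To prove Theorem \ref{T3} we move a vertex in short steps, holding its other distances fixed by means of a finite set of its neighbors. This is modeled on the proof of the Helly property for absolute retracts of bipartite graphs \cite{BDS}. Forcing a distance with auxiliary vertices is a standard device in \cite{ACM,Che22}.

\section{Background information}\label{sec:basics}

We write $\delta$ for the diameter, $N(v)$ for the set of neighbors of $v$, and $\Gamma_i$ for the set of vertices at distance $i$ from a basepoint. Vertices of $\Gamma_i$ have \emph{level} $i$. A triple $(i,j,k)$ of integers in $[0,\delta]$ is \emph{realized} if three vertices, not necessarily distinct, have these distances. It is \emph{even} or \emph{odd} according to its perimeter $i+j+k$. The \emph{geodesic} triples $(i,j,i+j)$ are always realized.

\begin{defn}
A connected graph is \emph{triangle-regular} if, whenever $(i,j,k)$ is realized and $d(u,v)=k$, some $w$ has $d(u,w)=i$ and $d(v,w)=j$.
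\end{defn}

Now let $\Gamma$ be metrically homogeneous. It has \emph{generic type} if $\Gamma_1$ is primitive and the common neighbors of two vertices at distance $2$ include an infinite independent set. It is \emph{antipodal} if $\delta<\infty$ and $|\Gamma_\delta|=1$. In that case each $u$ has an antipode $u^*$. Extending geodesics gives $d(u,v)+d(v,u^*)=\delta$ for all $v$, so all perimeters are at most $2\delta$.

Let $\Lambda$ be the set of $i$ such that $\Gamma_i$ contains an edge. Put $K_1=\inf\Lambda$ and $K_2=\sup\Lambda$, with $K_1=\infty$ and $K_2=0$ if $\Lambda=\emptyset$. Let $C_\epsilon$ be the least integer greater than $2\delta$ and of parity $\epsilon$ which is not a perimeter; it is $\infty$ if $\delta=\infty$. Put $C=\min(C_0,C_1)$ and $C'=\max(C_0,C_1)$. Let $n\le\infty$ be the least size of a clique which does not embed in $\Gamma$.

\begin{defn}
A triple with perimeter $p$ is \emph{feasible} if each entry is at most $p/2$ and, when $p$ is odd, $p>2K_1$ and each entry exceeds $p/2-K_2$. It is \emph{permissible} if in addition $p<C_\epsilon$, where $\epsilon$ is the parity of $p$.
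\end{defn}

\begin{defn}
If $\Gamma$ is not antipodal, a \emph{Henson constraint} of $\Gamma$ is a finite space with all nonzero distances in $\{1,\delta\}$ which does not embed in $\Gamma$. If $\Gamma$ is antipodal, it is a union of two cliques at mutual distance $\delta-1$, one possibly empty, of total size $n<\infty$.
\end{defn}

In the antipodal case such a space does not embed, since replacing one clique by its antipodes gives an $n$-clique. The results we quote are collected as Facts in the Appendix.

\section{Twists}\label{sec:twists}

Here we prove Theorem \ref{T1}. Fix $\Gamma$ and $\sigma$ as in its statement, and put
\[
\sigma(0)=0,\qquad i'=\sigma^{-1}(i),\qquad k=1',\qquad \ell=\sigma(1).
\]
The graph $\Gamma^\sigma$ is triangle-regular with twist $\sigma^{-1}$; arguments ``by symmetry'' refer to it. Let $i*j$ be the set of $h$ such that $(i,j,h)$ is realized in $\Gamma$. Extended to sets, this product is commutative. It is associative because it describes composition of the distance relations. The set $k*i'$ contains those of $(i\pm1)'$ which are defined, and nothing else except possibly $i'$.

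The first lemma, and the induction at the end of the section, follow arguments of \cite{Cou}.

\begin{lemma}\label{L:rho}
The diameter is finite and $k,\ell\ge2$. If $k=2$ or $\ell=2$, then $\sigma=\rho^{\pm1}$, or $\delta=3$ and $\sigma=\tau_0$.
\end{lemma}
\begin{proof}
The geodesic triples $(k,(i-1)k,ik)$ give $\sigma(ik)=i$ for $ik\le\delta$, by induction. As $\sigma$ is non-trivial, $k\ge2$, and then $\delta<\infty$. By symmetry $\ell\ge 2$, and it suffices to treat $\ell=2$.

In that case $\sigma(i)=2i$ for $i\le\delta/2$, and $|\sigma(i+1)-\sigma(i)|\le2$ for all $i<\delta$. So $\sigma$ lists the odd numbers monotonically on $(\delta/2,\delta]$. If it decreases there, then $\sigma=\rho$. Otherwise $2\lfloor\delta/2\rfloor-1\le2$, which leaves $\delta=3$ and $\sigma=(1\,2)=\tau_0$.
\end{proof}

Assume from now on that $k,\ell\ge3$. Then neither $(1,1,k)$ nor $(1,k,k)$ is realized. Omitting undefined terms, we get
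\begin{equation}\label{E:1k}
1*k=\{k-1,k+1\}=\{(\ell-1)',(\ell+1)'\}.
\end{equation}
In particular $k=\delta$ if and only if $\ell=\delta$.

\begin{lemma}
$\sigma(2)=2$.
\end{lemma}
\begin{proof}
Suppose $\sigma(2)\ne2$. Then $\sigma(2)\ge3$, so $1,2\notin k*k$.

First let $k<\delta$. Given $v$, choose $u$ at distance $k$ from $v$, and neighbors $u^\pm$ of $u$ at distances $k\pm1$ from $v$. No neighbor of $v$ is at distance $k$ from $u$. Those at distance $k\mp1$ from $u$ are at distance $k$ from $u^\pm$, so there is just one of each kind. Hence $\Gamma$ is a cycle, a contradiction.

So $k=\ell=\delta$, and $\sigma(\delta-1)=\delta-1$ by \eqref{E:1k}. Put $m=2'$, so that $3\le m\le\delta-2$. Then
\[
m\pm1\in1*(\delta*\delta)=(\delta-1)*\delta\subseteq\{(\delta-2)',\delta-1,1\}.
\]
Thus $m=\delta-2$ and $\sigma(\delta-3)=\delta-2$. By symmetry $\sigma(2)=\delta-2$. Hence $\delta=5$ and $\sigma=(1\,5)(2\,3)$.

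Now $1*5=\{4\}$, $4\in2*5$, and $(1,3,3)$ is not realized. From $3\in1*(2*5)=(1*2)*5$ we see that $(1,2,2)$ or $(5,3,3)$ is realized. By symmetry assume the former. Take an edge $xy$, a vertex $v$ at distance $2$ from both ends, and a common neighbor $w$ of $v$ and $y$. Take a geodesic $u,u_1,u_2,v$ with $d(u,x)=5$. Since no sphere of radius $3$ or $5$ contains an edge, we find in turn
\[
d(u,y)=4,\quad d(u,w)=4,\quad d(u_1,w)=3,\quad d(u_1,y)=4,\quad d(u_2,y)=3.
\]
But also $d(u_2,x)=3$, a contradiction.
\end{proof}

\begin{lemma}
$k=\ell\in\{\delta-1,\delta\}$.
\end{lemma}
\begin{proof}
Otherwise, by \eqref{E:1k} and symmetry, we may assume $k\le\delta-2$. Then $k\pm2\in k*2\subseteq\{k,2,3'\}$, so $k=4$ and $\sigma(6)=3$. By \eqref{E:1k}, $\{\sigma(3),\sigma(5)\}=\{\ell-1,\ell+1\}$, whence $\ell\ne4$ and $\ell<\delta$. By symmetry $\ell\le\delta-2$ would imply $\ell=4$, so $\ell=\delta-1$.

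As $(2,2,4')$ is realized, $4'\le4$, and the only possibility is $4'=3$. Hence $\delta=6$, $\sigma(1)=5$ and $\sigma(5)=6$. Now $4*5\subseteq\{1,5\}$, so $3\notin(4*5)*1$. But $3\in4*6\subseteq4*(5*1)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Write $k=\ell=D-1$ with $D=\delta+\epsilon$, and $\tau=\tau_\epsilon$. Put $h=\delta$ if $D$ is even and $h=(D-1)/2$ if $D$ is odd. On $[0,h]$ we have $\tau(i)=i$ for even $i$ and $\tau(i)=D-i$ for odd $i$.

We show by induction that $\sigma(\tau(i))=i$ for $i\le h$. The geodesic triple $(2,i-2,i)$ for even $i$, or $(k,i-1,D-i)$ for odd $i$, gives $\sigma(\tau(i))\le i$. The smaller values are already taken, so equality holds. If $D$ is even, we are done.

Let $D$ be odd. By symmetry $\sigma=\tau$ on $[0,h]$ as well. So $\sigma=\tau$ outside the set $O$ of odd numbers in $(h,\delta]$, which $\tau$ fixes pointwise. For $j\in O$ with $j\le D-2$, the triple $(k,k-j,j)$ has image $(1,j+1,\sigma(j))$. Thus $\sigma(j)\in\{j,j+2\}$, and likewise for $\sigma^{-1}$. If $\sigma\ne\tau$, it follows that $D=\delta\ge5$ and that $\sigma$ exchanges $\delta-2$ and $\delta$.

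The triple $(2,\delta-4,\delta-2)$ then forces $\sigma(\delta-4)=\delta-1$. So $\delta=5$ and $\sigma=(1\,4)(3\,5)$. Here $4*3\subseteq\{1,3\}$, so $5\notin(4*3)*1$. But $5\in4*2\subseteq4*(3*1)$, a contradiction.
\end{proof}

\section{Twistable graphs}\label{sec:twistable}

We now deduce Theorem \ref{T2} from Theorem \ref{T3}. By Fact \ref{F:Cou}, the task is to find all graphs with the parameters in Table \ref{tab}.

\begin{table}[ht]\centering
\begin{tabular}{cc|c|cccc}
&$\sigma$&$\delta$&$K_1$&$K_2$&$C$&$C'$\\\hline
(a)&$\rho$&$\ge3$&$1$&$\delta$&$2\delta+2$&$2\delta+3$\\
(b)&$\rho^{-1}$&$\ge3$&$\delta$&$\delta$&$3\delta+1$&$3\delta+2$\\
(c)&$\tau_\epsilon$&$\ge3$&$\lfloor\frac{\delta+\epsilon}2\rfloor$&$\lceil\frac{\delta+\epsilon}2\rceil$&$2(\delta+\epsilon)+1$&$2(\delta+\epsilon)+2$\\
(d)&$\tau_\epsilon$&$\ge3$, $\equiv\epsilon\bmod2$&$\infty$&$0$&$2\delta+1$&$2(\delta+\epsilon)+2$\\\hline
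(e)&$\tau_1$&$3,4$&$1$ or $2$&$\delta-1$&$\delta+7$&$3\delta+2$\\
(f)&$\tau_1$&$3,4$&$1$&$\delta-1$&$2\delta+3$&$2\delta+4$
\end{tabular}
\caption{Coulson's parameters for twistable graphs}\label{tab}
\end{table}

For $\delta=3,4$, take the finite spaces whose triangles are permissible for row (e) with $K_1=1$. Forbid $m$ points at mutual distance $1$ and $m'$ points at mutual distance $\delta$; the value $\infty$ imposes no condition. Let $\Gamma[m,m']$ be the Fra\"iss\'e limit. It exists by Fact \ref{F:adm}: taking $m=3$ changes $K_1$ to $2$, taking $m'=3$ changes $(C,C')$ to $(2\delta+3,2\delta+4)$, and each resulting set of parameters falls under case III. The graph $\Gamma[3,3]$ lies in row (c).

\begin{proof}[Proof of Theorem \ref{T2}]
By Fact \ref{F:adm}, each set of parameters in rows (a)--(d) belongs to a graph determined by its triangles. Row (d) falls under case I, row (c) under case II unless $\epsilon=1$ and $\delta\le4$, and the rest under case III. We must prove uniqueness. Note that twisting preserves metric homogeneity, and preserves generic type by Fact \ref{F:gen}.

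Uniqueness in row (b) follows from Theorem \ref{T3} and Lemma \ref{L:double} below. Twisting by $\rho$ carries row (a) into row (b), so uniqueness holds in row (a) too.

In rows (c) and (d) with $\delta+\epsilon\ge4$, we have $n=3$ and no triangle with sides in $\{1,\delta\}$ is permissible. So Henson constraints exclude nothing further. In row (c) with $\delta=3$ and $\epsilon=0$, the graph is antipodal and $\tau_0=(1\,2)$. The twisted graph contains an infinite set at mutual distance $2$, so $n=\infty$ and there are no Henson constraints.

In rows (e) and (f), neither $(1,1,\delta)$ nor $(1,\delta,\delta)$ is permissible. So a Henson constraint with permissible triangles is equilateral, and Theorem \ref{T3} shows that the graph is some $\Gamma[m,m']$.

Finally, $\rho^{\pm1}$ exchange rows (a) and (b). For $\delta\le4$ we have $\tau_1=(1\,\delta)$, which takes $\Gamma[m,m']$ to $\Gamma[m',m]$. When $\delta\equiv\epsilon\pmod 2$, the twist $\tau_\epsilon$ preserves parity, and so preserves row (d). As $\tau_\epsilon$ is an involution, it must preserve row (c) as well.
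\end{proof}

\section{Structure of metrically homogeneous graphs}\label{sec:structure}

This section proves Theorem \ref{T3}. By Fact \ref{F:ACM} we may assume that
\[
\Gamma\text{ is metrically homogeneous of generic type, with }4\le\delta\le\infty .
\]
Bounds involving an infinite parameter are read in the obvious way. Levels are measured from a basepoint $a$.

Let $Q$ be the graph on the set of distances in which $i\sim j$ means that $|i-j|=1$ or $i=j\in\Lambda$. The levels along a walk in $\Gamma$ form a walk in $Q$. A step from $i$ to $i$ is \emph{flat}.

By Fact \ref{F:LW}, $N(v)$ is an infinite independent set if $n=3$. If $n\ge4$, it is the generic graph with no $(n-1)$-clique, which is the random graph when $n=\infty$. Call a finite set \emph{small} if it has diameter at most $2$ and no $(n-1)$-clique. By homogeneity, a finite set has a common neighbor if and only if it is small.

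\subsection{Local analysis}

The first two lemmas overlap with the local analysis in \cite{Che22}. We include proofs.

\begin{lemma}\label{L:common}\leavevmode
\begin{enumerate}
\item[(a)] The common neighbors of two vertices at distance $2$ contain a copy of every small set.
\item[(b)] For $1\le i<\delta$, a small subset of $\Gamma_i$ has common neighbors at both levels $i\pm1$.
\item[(c)] For $0\le i<\delta$, the edges between $\Gamma_i$ and $\Gamma_{i+1}$ connect $\Gamma_i\cup\Gamma_{i+1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) For $n=3$ this is part of generic type. Let $n\ge4$, let $d(u,v)=2$, and put $M=N(u)\cap N(v)$. This homogeneous graph contains an infinite independent set. Looking inside the neighborhood of a vertex, we see that it also contains an induced path on three vertices and all cliques of size less than $n-1$. By Fact \ref{F:LW}, it suffices to show that $M$ is not complete multipartite.

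Suppose it is. Take independent $p,q,r\in M$, and $w\in N(u)$ adjacent to $p$ and $q$ but not to $r$. The complete multipartite graph $N(p)\cap N(q)$ contains $u,v,w$, so $w$ is adjacent to $v$. Then $w\in M$ is adjacent to $p$ but not to $r$, which is impossible.

(b) Apply (a) to a pair at distance $2$ with levels $i\pm1$, and use homogeneity over $a$.

(c) Use induction on $i$. By (b), two vertices of $\Gamma_i$ with a common neighbor in $\Gamma_{i-1}$ have one in $\Gamma_{i+1}$.
\end{proof}

In particular, if $n\ge4$ then $\Lambda$ contains every $i$ with $1\le i<\delta$.

\begin{lemma}\label{L:nbrs}
Let $z\in\Gamma_l$ and $j=l\pm1$, where $1\le j\le\delta$, and $j<\delta$ if $\Gamma$ is antipodal.
\begin{enumerate}
\item[(a)] $z$ has at least two neighbors at level $j$, and infinitely many if $j<\delta$.
\item[(b)] If $l\in\Lambda$, then $z$ has non-adjacent neighbors at levels $l$ and $j$.
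\item[(c)] If $n=3$, $l\in\Lambda$ and $l<\delta$, then $z$ has infinitely many neighbors at level $l$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) For $j<\delta$ use Lemma \ref{L:common}(a). For $j=\delta$, if there were only one such neighbor, then Lemma \ref{L:common}(c) would give $|\Gamma_\delta|=1$.

(b) This is clear if $n=3$. Otherwise take distinct $x_1,x_2\in N(z)\cap\Gamma_j$ and $u\in N(z)\cap\Gamma_l$. Choose a further $v\in N(z)$ adjacent to $x_1$ but not to $x_2$ or $u$. Its level is $j$ or $l$, so $(u,v)$ or $(v,x_2)$ will do.

(c) The graph $\Gamma_l$ is connected by Fact \ref{F:conn}, and contains an infinite set at mutual distance $2$. By homogeneity, all pairs from this set have the same path distance within $\Gamma_l$. So this vertex-transitive graph is not locally finite.
\end{proof}

\begin{lemma}\label{L:two}
Let $d(x,x')=2$, with $x,x'$ at levels $i,j$, and let $i\sim l\sim j$. Then $x$ and $x'$ have a common neighbor at level $l$.
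\end{lemma}
\begin{proof}
By homogeneity it suffices to find a vertex of $\Gamma_l$ with distinct non-adjacent neighbors at levels $i,j$. This is clear if $|i-j|=2$, and is Lemma \ref{L:nbrs}(b) if $|i-j|=1$. If $i=j=l$, it holds because $\Gamma_l$ is connected and not complete. If $i=j=l\pm1$ and $i<\delta$, use Lemma \ref{L:common}(b).

There remains $i=j=\delta$, $l=\delta-1$. For $n=3$ use Lemma \ref{L:nbrs}(a). Let $n\ge4$, and suppose that all common neighbors of non-adjacent pairs in $\Gamma_\delta$ lie in $\Gamma_\delta$. Take a common neighbor $w$ of $x,x'$, and $y\in N(w)\cap\Gamma_{\delta-1}$. Inside $N(w)$ the pair $x,x'$ has three independent common neighbors. They lie in $\Gamma_\delta$, so two of them, say $v,v'$, are not adjacent to $y$. The independent set $\{y,v,v'\}$ has two non-adjacent common neighbors in $N(w)$. These lie in $\Gamma_\delta$ and are adjacent to $y$, a contradiction.
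\end{proof}

\begin{lemma}\label{L:interval}
The set $\Lambda$ is an interval.
\end{lemma}
\begin{proof}
Suppose that $J$ is a maximal interval in $\Lambda$ and $J\ne\Lambda$. Call an edge \emph{$J$-flat for $x$} if its ends have the same distance from $x$, and this distance is in $J$.

A closed walk of length $4$ in $Q$ has an even number of flat steps, and cannot have flat steps both in and outside $J$. So a $4$-cycle has an even number of $J$-flat edges for $x$. If two geodesics from $u$ to $w$ have different penultimate vertices, these have a common neighbor closer to $u$, by Lemma \ref{L:common}(b). By induction on $d(u,w)$, the parity of the number of $J$-flat edges for $x$ is the same on all geodesics from $u$ to $w$.

Fix an edge $xx'$, and put $Z=\{v:d(v,x)=d(v,x')\in J\}$. Choose $u\in Z$, and $w$ with $d(w,x)=d(w,x')\in\Lambda\setminus J$. Some automorphism fixes $u,w$ and exchanges $x,x'$. So on a geodesic from $u$ to $w$, the numbers of $J$-flat edges for $x$ and for $x'$ have even sum.

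On the other hand, an edge has exactly one end in $Z$ if and only if it is $J$-flat for exactly one of $x,x'$. To see this, note that $d(\cdot,x)-d(\cdot,x')$ changes parity along an edge just when the edge is flat for exactly one of $x,x'$, and that consecutive elements of $\Lambda$ are both in $J$ or both outside it. Since $u\in Z$ and $w\notin Z$, the sum is odd, a contradiction.
\end{proof}

\begin{lemma}\label{L:geod}
Let $d(x,x')=k$, with $x,x'$ at levels $i,j$. Every walk of length $k$ from $i$ to $j$ in $Q$ is the sequence of levels along a geodesic from $x$ to $x'$.
\end{lemma}
\begin{proof}
Call two walks in $Q$ equivalent if one can be turned into the other, through walks, by changing one interior term at a time. By Lemma \ref{L:two}, it suffices to show that all walks of length $k$ from $i$ to $j$ are equivalent.

A backtrack $(l,l',l)$ can be moved along a walk, by changing $(l,l',l,l'')$ to $(l,l'',l,l'')$. So each walk is equivalent to a walk $W$ followed by backtracks. Choose $W$ as short as possible; it is then monotone between flat steps. A flat step can be moved past any step with both ends in $\Lambda$. By Lemma \ref{L:interval}, two flat steps could be brought together to form a backtrack. So $W$ has at most one, and it has one exactly when $k-i-j$ is odd.

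If the level of the flat step lies between $i$ and $j$, the step can be moved to any such level in $\Lambda$. Otherwise its level is the point of $\Lambda$ nearest to $i$ and $j$, since moving it towards them would create a backtrack. Thus $W$ is unique up to equivalence, and the lemma follows.
\end{proof}

\subsection{Triangles}

\begin{prop}\label{P:tri}
A triple is realized if and only if it is permissible.
\end{prop}
\begin{proof}
If $(i,j,k)$ is realized and odd, a geodesic of length $k$ from level $i$ to level $j$ has a flat step, at some level $\lambda\in\Lambda$. Thus
\begin{equation}\label{E:flat}
|i-\lambda|+|j-\lambda|<k.
\end{equation}
This gives $p>2K_1$ and $k>p/2-K_2$. So realized triples are feasible.

Conversely, if $(i,j,k)$ is feasible, then $Q$ has a walk of length $k$ from $i$ to $j$. This is clear in the even case. In the odd case $\Lambda$ meets the interval $(p/2-k,p/2)$, and any $\lambda$ in the intersection satisfies \eqref{E:flat}. Lemma \ref{L:geod}, with basepoint $b$, now gives the following.
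\begin{quote}
$(*)$ Suppose $d(y,a)=k$, $d(y,b)=r$ and $d(a,b)=m$. If $r'\sim r$ and $(k-1,r',m)$ is feasible, then $y$ has a neighbor at distances $k-1$ and $r'$ from $a$ and $b$.
\end{quote}

The feasible triples of perimeter $p$ are those whose entries lie in a certain interval and have sum $p$. Any two are joined within this set by steps which lower one entry by $1$ and raise another by $1$. By $(*)$, if one is realized then all are. In that case consider the one whose entries differ by at most $1$. If $p\ge2$ is even, or $p\ge2K_1+3$ is odd, lowering its two largest entries by $1$ gives a feasible triple. By $(*)$ this is realized. So the perimeters of each parity form an initial segment of $0,2,4,\dots$ or of $2K_1+1,2K_1+3,\dots$, respectively.

In view of the definition of $C_\epsilon$, it remains to show that feasible triples with $p\le2\delta$ are realized. Even perimeters up to $2\delta$ occur in geodesic triples. For odd perimeters, let $\Lambda\ne\emptyset$. It suffices to find an odd triangle with a side $i$, for each $1\le i<\delta$, since its perimeter exceeds $2i$. If $K_1=1$, take $(1,i,i)$. Let $K_1>1$, and suppose there is none. Any $u,v$ at distance $2$ are at distance $i$ from a common vertex, so $d(u,w)\equiv d(v,w)\pmod2$ for all $w$. But $(2,K_1-1,K_1)$ is realized, by Lemma \ref{L:nbrs}(b).
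\end{proof}

\begin{lemma}\label{L:edge}
Suppose $d(y,a)=k$, $d(y,b)=r$ and $d(a,b)=m$. If $l\sim k$, $r'=r\pm1$ and $(l,r',m)$ is permissible, then $y$ has a neighbor at distances $l$ and $r'$ from $a$ and $b$.
\end{lemma}
\begin{proof}
For $r'=r-1$ this is $(*)$, with $a$ and $b$ exchanged. For $r'=r+1$, apply the first case to a realization of $(l,r',m)$ and use homogeneity.
\end{proof}

\begin{lemma}\label{L:arith}\leavevmode
\begin{enumerate}
\item[(a)] If both triples $(j\pm1,r,m)$ are permissible and $1\le r<\delta$, then so are both triples $(j,r\pm1,m)$.
\item[(b)] Suppose $K_1\ne\delta$, $m\ge1$, and $(\delta,r,m)$ is permissible. Then $(\delta-1,r+1,m)$ is permissible if $r<\delta$, and $(\delta-1,r-1,m)$ is permissible if $r\ge2$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The old and new perimeters are $p=j+1+r+m$ and $p-2$. We know that $j,r,m\le p/2-1$, and for odd $p$ that $j,r,m>p/2-K_2$. The required bounds follow.

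(b) Let $p=\delta+r+m\ge2\delta$. The first triple has perimeter $p$, and its two new entries lie between $r$ and $\delta$. The second has perimeter $p-2$, and $m\le\delta+r-2$. If $p$ is odd, then $p-2\ge2\delta-1>2K_1$. The other bounds are inherited.
\end{proof}

For changes of parity we need conditions which do not mention parity. Suppose $\Lambda\ne\emptyset$. Given $r$ and $m$, put $s=r+m$ and $t=|r-m|$. Let $F(r,m)$ be the set of integers $k$ with
\begin{equation}\label{E:F}
\max(t,\ s-2K_2,\ 2K_1-s)\ \le\ k\ \le\ \min(s,\ \delta,\ 2K_2-t,\ C-1-s).
\end{equation}
If $k\in F(r,m)$, then $(k,r,m)$ is permissible. Conversely, suppose two permissible triples differ by $1$ in a single entry. Then both satisfy their respective inequalities \eqref{E:F}. Indeed, the odd one satisfies the bounds involving $K_1$ and $K_2$ strictly, and of two consecutive perimeters the larger is less than $C$.

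\begin{lemma}\label{L:F}
If some triple $(k,r,m)$ is odd and permissible, and $r'=r\pm1$ lies in $[0,\delta]$, then $F(r,m)\cap F(r',m)\cap\Lambda\ne\emptyset$.
\end{lemma}
\begin{proof}
Let $d(a,b)=m$. The sphere of radius $r$ about $b$ contains vertices with both parities of $d(\cdot,a)+d(\cdot,b)$. By Lemma \ref{L:common}(c), they are joined by a path whose distances from $b$ alternate between $r$ and $r'$. The parity changes along some edge, and this edge is flat for $a$, say at level $\lambda$. Then $\lambda\in\Lambda$, and both $(\lambda,r,m)$ and $(\lambda,r',m)$ are realized.
\end{proof}

\subsection{Moving a vertex}

In this subsection $K_1\ne\delta$. Let $B$ be a finite nonempty set of vertices, and let $y,a\notin B$. Put
\[
T=\{k:(k,d(y,b),d(a,b))\text{ is permissible for all }b\in B\}.
\]
We wish to move $y$ to other levels in $T$ without changing its distances to $B$. Call $k,k'$ \emph{linked} if $|k-k'|=2$, or if $|k-k'|=1$ and one of them is in $\Lambda$.

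\begin{lemma}\label{L:chain}
Let $k,k^*\in T$ with $k^*\ge2$. There is a chain in $T$ from $k$ to $k^*$ whose consecutive terms are linked and whose interior terms $j$ satisfy $2\le j<\delta$.
\end{lemma}
\begin{proof}
The elements of $T$ of one parity are cut out by inequalities, so they are joined by steps of $2$. Suppose that $k$ and $k^*$ have opposite parities, and call them $k_1<k_2$. We must find a linked pair of consecutive elements of $T$.

For $b\in B$ let $s_b,t_b,F_b$ correspond to $(r,m)=(d(y,b),d(a,b))$. One of the triples $(k_1,r,m)$, $(k_2,r,m)$ is odd, and $F_b$ meets $\Lambda$ by Lemma \ref{L:F}. These facts give
\begin{gather*}
t_b\le k_1,\qquad t_b<K_2,\qquad s_b-2K_2<k_2,\qquad s_b-2K_2\le K_2,\qquad 2K_1-s_b<K_1,\\
\min(s_b,\delta)\ge\max(k_2,K_1),\qquad 2K_2-t_b>K_2,\qquad C-1-s_b\ge K_1.
\end{gather*}
Also $C-1-s_b>k_1$, because $k_1+s_b$ and $k_2+s_b$ are perimeters of opposite parities.

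Hence each term on the left of \eqref{E:F}, for any $b$, is strictly less than each term on the right, for any $b'$, except perhaps for the pair $s_b-2K_2$ and $C-1-s_{b'}$. For this pair take the largest value $s$ of $s_b$. The corresponding $F_b$ is nonempty, so $s-2K_2\le C-1-s$. Equality would give $C_1=C=2s-2K_2+1$. This is impossible, since the odd triple for that $b$ has perimeter at least $2s-2K_2+1$.

So $\bigcap_bF_b\subseteq T$ is an interval with at least two elements. It meets $\Lambda$, since pairwise intersecting intervals have a common point. This provides the linked pair.

Now take a shortest chain. If $\delta$ is an interior term, its neighbors in the chain are $\delta-1$ and $\delta-2$. These are linked, since $K_1\ne\delta$, and the chain could be shortened. Likewise $0$ is not an interior term. If $1$ is interior, its neighbors are linked unless they are $0$ and $3$; here we use that $1\in\Lambda$ implies $2\in\Lambda$.

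In the remaining case the chain begins $0,1,3$. Then $K_1=1$, and $d(y,b)=d(a,b)$ for all $b\in B$. The triple $(2,r,r)$ is realized for $1\le r<\delta$. If $r=\delta$ occurs, then $\Gamma_\delta$ realizes the distances $1$ and $3$, and hence $2$ by Fact \ref{F:conn}. So we may begin with $0,2,3$ instead.
\end{proof}

\begin{lemma}\label{L:wit}
Let $k=d(y,a)$, and let $k'\in T$ be linked to $k$. There is a finite set $U\subseteq N(y)$ such that:
\begin{enumerate}
\item[(i)] the level of each vertex of $U$ is adjacent in $Q$ to both $k$ and $k'$;
\item[(ii)] every common neighbor $z$ of $U$ has $d(z,b)=d(y,b)$ for all $b\in B$ with $d(y,b)<\delta$;
\item[(iii)] $U\cap\Gamma_\delta\subseteq B$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $b\in B$, with $r=d(y,b)<\delta$ and $m=d(a,b)$. If $r=1$, put $b$ in $U$. Otherwise put in $U$ two neighbors of $y$ at distances $r-1$ and $r+1$ from $b$. This ensures (ii). By Lemma \ref{L:edge}, for each $r'=r\pm1$ we only need a level $l<\delta$, adjacent to both $k$ and $k'$, with $(l,r',m)$ permissible.

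If $|k-k'|=2$, take the midpoint, by Lemma \ref{L:arith}(a). If $\{k,k'\}=\{\delta-1,\delta\}$, then $\delta-1\in\Lambda$, and we take $l=\delta-1$ by Lemma \ref{L:arith}(b).

Otherwise consider the intervals $\{k,k'\}$, $\Lambda$ and $F(r',m)$. The first two meet by hypothesis, and the last two by Lemma \ref{L:F}. The first and last meet because $\{k,k'\}\subseteq F(r,m)$ and the ends of the nonempty interval $F(r',m)$ are within $1$ of those of $F(r,m)$. Take $l$ in all three.
\end{proof}

It remains to find a common neighbor of $U$ at level $k'$. For steps of $2$ this is Lemma \ref{L:common}(b). The next lemma deals with steps of $1$.

\begin{lemma}\label{L:twin}
Let $y\in\Gamma_k$, and let $k'=k\pm1$ with $2\le k'<\delta$. Let $U\subseteq N(y)$ be finite, with all its levels adjacent in $Q$ to both $k$ and $k'$. If $n=3$, assume $|U\cap\Gamma_\delta|\le1$. If $n\ge4$ and $\Gamma$ is antipodal, assume $k'\le\delta-2$. Then $U$ has a common neighbor at level $k'$.
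\end{lemma}
\begin{proof}
If $n=3$, the isometry type of $U$ over $a$ is determined by the number of its vertices at each level. By Lemma \ref{L:nbrs}, a vertex of $\Gamma_{k'}$ has enough neighbors at each of these levels, and homogeneity applies. So let $n\ge4$, and put $k''=2k'-k$.

\smallskip\noindent\emph{Claim 1. Some $c\in\Gamma_{k''}$ is adjacent to all of $U\cap\Gamma_{k'}$ and at distance $2$ from $y$ and from all of $U\cap\Gamma_k$.}

The graph $N(y)$ is connected, so if it meets $\Gamma_k$ it has an edge between levels $k$ and $k'$. By homogeneity each $u\in U\cap\Gamma_k$ has a neighbor in $N(y)\cap\Gamma_{k'}$. Apply Lemma \ref{L:common}(b) to a finite nonempty subset of $N(y)\cap\Gamma_{k'}$ containing these neighbors and $U\cap\Gamma_{k'}$.

\smallskip\noindent\emph{Claim 2. The lemma holds for $k=1$, $k'=2$.}

Put $U_i=U\cap\Gamma_i$. Enlarging $U$, we may assume that $U_1\ne\emptyset$ and that each vertex of $U_2$ has a neighbor in $U_1$.

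There is a neighbor $v$ of $a$ at distance $2$ from $y$ and at distance $3$ from all of $U_2$. Indeed, take $v_0$ at distance $2$ from $y$. As $\delta\ge4$, Lemma \ref{L:common}(a) gives a copy of $U_2$ in $N(y)$ at distance $3$ from $v_0$. Any common neighbor of $y$ and $v_0$ is at distance $2$ from this copy, so homogeneity gives $v$.

Apply Claim 1 to $U_1\cup\{v\}\subseteq N(a)$, with $y$ as the basepoint. We get $c$ at distance $3$ from $y$, adjacent to $v$, and at distance $2$ from $U_1$. The set $U_1\cup\{v,c\}$ is small, so it has a common neighbor $a'$. Then $d(a',y)=2$. For $u\in U_2$ we have $d(a',u)=2$, since $u$ has a neighbor in $U_1$ and $d(u,v)=3$. So some automorphism fixes $U$ pointwise and takes $a'$ to $a$. The image of $y$ is the required vertex.

\smallskip\noindent\emph{The general case.} Take $c$ as in Claim 1. Put $E=\{c\}$ if $U$ meets $\Gamma_k$, and $E=\{c,y\}$ otherwise. The set $U\cup E$ has diameter at most $2$ and meets levels $k$ and $k''$.

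Consider an edge $ue$ with $u\in U$ and $e\in E$; necessarily $u\in\Gamma_{k'}$. Change its length to $2$ in the space $U\cup E\cup\{a\}$. All triangles remain permissible: those with sides in $\{1,2\}$ are realized, and $(2,k',k'\pm1)$ is realized by Lemma \ref{L:nbrs}(b). No point of this space is at distance $\delta$ from $u$. So Lemma \ref{L:wit} and Claim 2, applied to the vertex $u$ with basepoint $e$, show that the modified space embeds in $\Gamma$.

Repeat this for all such edges. The resulting copy of $U\cup E$ is small, and a common neighbor of it has level $k'$. The isometry type of $U\cup\{a\}$ has not changed, so homogeneity completes the proof.
\end{proof}

\subsection{Embedding finite spaces}

Let $A\subseteq\Gamma$ be finite, and let $f$ assign a nonzero distance to each point of $A$. Call $f$ \emph{permissible} if all triples $(f(a),f(b),d(a,b))$ are permissible. A vertex $y$ \emph{realizes} $f$ if $d(y,a)=f(a)$ for all $a\in A$.

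\begin{prop}\label{P:ext}
Let $K_1\ne\delta$. A permissible function $f$ on $A$ is realized in each of the following cases.
\begin{enumerate}
\item[(a)] $\Gamma$ is antipodal, $A$ is closed under antipodes, and $f^{-1}(1)$ is small.
\item[(b)] $\Gamma$ is not antipodal, and at most one $a\in A$ has $f(a)\in\{1,\delta\}$.
\end{enumerate}
\end{prop}
\begin{proof}
Start with a common neighbor $y$ of $f^{-1}(1)$. In case (a) we have $f(a)+f(a^*)=\delta$, so $y$ is also correct wherever $f=\delta-1$. If $f^{-1}(1)$ is empty, start instead by meeting any one requirement.

Meet the remaining requirements one at a time, leaving a value $\delta$ until last. Suppose $y$ is correct on $B$, and let $a$ be the next point. Both $d(y,a)$ and $f(a)$ lie in $T$, and we join them by the chain of Lemma \ref{L:chain}. In case (a) with $n\ge4$ we choose the chain differently. There a triple is permissible exactly when it is metric with perimeter at most $2\delta$, so $T$ is an interval. We take steps of $2$, followed if necessary by one step of $1$, which ends at $f(a)\le\delta-2$.

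For each step $k\to k'$ take $U$ as in Lemma \ref{L:wit}. It suffices to find a common neighbor of $U$ at level $k'$. For a step of $2$ use Lemma \ref{L:common}(b). For a step of $1$ with $k'<\delta$ use Lemma \ref{L:twin}. Its condition for $n=3$ holds because $U\cap\Gamma_\delta$ is empty in case (a) and lies in $f^{-1}(1)$ in case (b). For a step from $\delta-1$ to $\delta$, the function $f$ omits the value $1$. Then $U\subseteq\Gamma_{\delta-1}$, and Lemma \ref{L:common}(b) applies.
\end{proof}

We can now hold the distance $\delta$ fixed as well.

\begin{lemma}\label{L:delta}
Suppose $\Gamma$ is not antipodal and $K_1\ne\delta$. Let $U\subseteq N(y)$ be finite, let $S$ be a finite set at distance $\delta$ from $y$, and let $2\le k'<\delta$. Assume that all levels of $U$ are adjacent to $k'$ in $Q$, and that $(\delta,k',d(a,s))$ is permissible for all $s\in S$. Then some $z\in\Gamma_{k'}$ is adjacent to all of $U$ and at distance $\delta$ from all of $S$.
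\end{lemma}
\begin{proof}
If $U$ meets both levels $k'\pm1$, take $z=y$. Otherwise let $j=k'\pm1$ be a level missed by $U$. Let $f$ take the value $2$ on $U$ and $\delta-1$ on $S$. Extend it to $f_1$ by $f_1(a)=j$, and separately to $f_2$ by $f_2(y)=1$.

Both extensions are permissible. A pair in $U$ gives $(2,2,2)$, or $(2,2,1)$ when $n\ge4$. Pairs involving $y$ give geodesic triples. A pair $(u,a)$ gives a geodesic triple, or $(2,j,k')$ with $k'\in\Lambda$, which is covered by Lemma \ref{L:nbrs}(b). For pairs $(s,u)$, $(s,s')$ and $(s,a)$, apply Lemma \ref{L:arith}(b) to $(\delta,1,d(s,u))$, $(\delta,\delta,d(s,s'))$ and $(\delta,k',d(s,a))$ respectively.

By Proposition \ref{P:ext}(b), there are vertices $c_1,c_2$ realizing $f_1,f_2$. An automorphism fixing $U\cup S$ pointwise takes $c_2$ to $c_1$. It takes $y$ to a vertex adjacent to $U\cup\{c_1\}$ and at distance $\delta$ from $S$. So we may add to $U$ a vertex at level $j$ and keep the hypotheses. After at most two rounds, $U$ meets both levels.
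\end{proof}

\begin{proof}[Proof of Theorem \ref{T3} for $K_1\ne\delta$]
The conditions are necessary. For sufficiency, let $A$ be a counterexample of least size. By Proposition \ref{P:tri}, $|A|\ge4$.

Suppose $\Gamma$ is antipodal. Take $x\in A$, embed $A\setminus\{x\}$ in $\Gamma$, and put $f=d(x,\cdot)$. If $f(b)=\delta$ for some $b$, then $b^*$ realizes $f$. Otherwise extend $f$ to the antipodes by $f(b^*)=\delta-f(b)$. This is consistent by the perimeter bound. It is permissible, since replacing a vertex of a realized triangle by its antipode gives a realized triangle. An $(n-1)$-clique in $f^{-1}(1)$ would give a Henson constraint in $A$ containing $x$. So Proposition \ref{P:ext}(a) embeds $A$, a contradiction.

Suppose $\Gamma$ is not antipodal. As $A$ is not a Henson constraint, it has points $x,a$ with $2\le d(x,a)<\delta$. Embed $A\setminus\{x\}$ in $\Gamma$, and put $B=A\setminus\{x,a\}$. By minimality and homogeneity, some $y\in\Gamma$ has the same distances to $B$ as $x$ has. Let $S$ be the set of points of $B$ at distance $\delta$ from $y$.

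Join $d(y,a)$ to $d(x,a)$ by the chain of Lemma \ref{L:chain}. Each step $k\to k'$ has $2\le k'<\delta$. Lemmas \ref{L:wit} and \ref{L:delta} therefore replace $y$ by a vertex at level $k'$ with the same distances to $B$. The last step embeds $A$, a contradiction.
\end{proof}

The following lemma completes the proof of Theorem \ref{T3}. It also holds in diameter $3$, as needed in Section \ref{sec:twistable}.

\begin{lemma}\label{L:double}
Let $\Gamma$ be metrically homogeneous of generic type with $3\le K_1=\delta<\infty$. A finite metric space embeds in $\Gamma$ if all its triangles do.
\end{lemma}
\begin{proof}
Form the bipartite double $\widehat\Gamma$ on $\Gamma\times\{0,1\}$, joining $(u,0)$ to $(v,1)$ when $u,v$ are adjacent. Flat steps in $\Gamma$ occur only at level $\delta$. So the distance from $(u,e)$ to $(v,e')$ is whichever of $d(u,v)$ and $2\delta+1-d(u,v)$ has the parity of $e+e'$.

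An isometry between finite subsets of $\widehat\Gamma$ thus projects to one of $\Gamma$, and either preserves or exchanges the two sides. Hence it extends to an automorphism. So $\widehat\Gamma$ is metrically homogeneous. It is bipartite and antipodal of generic type, with diameter $2\delta+1$ and $n=3$. By the case already proved, its finite subspaces are determined by its triangles.

Given a space whose triangles embed in $\Gamma$, replace each odd distance $i$ by $2\delta+1-i$. The new triangles embed in $\Gamma\times\{0\}$, so the new space embeds in $\widehat\Gamma$. Projecting to $\Gamma$ embeds the original space.
\end{proof}

(When $\delta=K_1=\infty$ there are no odd triples. The restriction $K_1\ne\delta$ above is meant only for finite $\delta$, and this case is covered by the preceding argument.)

\section{Appendix: Known results}

\begin{fact}[\cite{LW}]\label{F:LW}
A countable homogeneous graph containing an infinite independent set is a disjoint union of cliques, a complete multipartite graph, the generic graph omitting an $m$-clique for some $3\le m<\infty$, or the random graph.
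\end{fact}

\begin{fact}[\cite{Che11}]\label{F:gen}
An infinite metrically homogeneous graph of finite diameter at least $3$ has generic type.
\end{fact}

\begin{fact}[{\cite{Che22}; see also \cite[Appendix]{Cou}}]\label{F:conn}
If $\Gamma$ is metrically homogeneous of generic type and $\Gamma_i$ contains an edge, then the graph induced on $\Gamma_i$ is connected.
\end{fact}

\begin{fact}[\cite{ACM}]\label{F:ACM}
Theorem \ref{T3} holds for $\delta=3$.
\end{fact}

\begin{fact}[{\cite{Che22}; see also \cite{Ara}}]\label{F:adm}
Let $3\le\delta<\infty$ and $2\delta<C_0,C_1\le3\delta+2$, with $C_0$ even and $C_1$ odd. The finite spaces with permissible triangles are the finite subspaces of a metrically homogeneous graph of generic type with the given parameters in each of the following cases.
\begin{enumerate}
\item[I.] $K_1=\infty$, $K_2=0$ and $C_1=2\delta+1$.
\item[II.] $1\le K_1\le K_2\le\delta$, $C=2K_1+2K_2+1\le2\delta+K_1$, $C'=C+1$, $K_1+K_2\ge\delta$ and $K_1+2K_2\le2\delta-1$.
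\item[III.] $1\le K_1\le K_2\le\delta$, $C>2\delta+K_1$, $K_1+2K_2\ge2\delta-1$ and $3K_2\ge2\delta$. Moreover $C\ge2\delta+K_1+2$ if $K_1+2K_2=2\delta-1$, and $C\ge2\delta+K_2$ if $C'>C+1$.
\end{enumerate}
In case III with $K_1<\delta$ and $C>2\delta+2$, one may also forbid any family of spaces with at least four points and all nonzero distances in $\{1,\delta\}$.
\end{fact}

\begin{fact}[{\cite[Theorems 1 and 2]{Cou}}]\label{F:Cou}
A metrically homogeneous graph of generic type with $\delta\ge3$ has a non-trivial twist $\sigma$ if and only if $\delta<\infty$ and $\sigma$ appears with the parameters of the graph in a row of Table \ref{tab}.
\end{fact}

\end{document}
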